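\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{hypM}{Hypothesis M}
\newtheorem*{hypHL}{Hardy--Littlewood conjecture}
\theoremstyle{remark}
\newtheorem{definition}[proposition]{Definition}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ep}{\epsilon}
\newcommand{\sub}{\subseteq}

\title{Gilbreath's Conjecture and the Primes Modulo Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gilbreath's conjecture says that every row of iterated absolute differences of the primes begins with $1$. We show that almost every row does, assuming only a pseudorandomness hypothesis on the residues of the primes modulo $4$. Assuming also a uniform Hardy--Littlewood conjecture, we show that all but finitely many rows do. The main tool is unconditional: in the absence of long runs of zeros, the last iterated difference of a sequence is at most the greatest common divisor of nearly all of one early row.
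\end{abstract}

\maketitle

\section{Introduction}

Let $p_j$ be the $j^{\text{th}}$ prime. Put $a_{0,j}=p_j$ and $a_{i,j}=|a_{i-1,j}-a_{i-1,j+1}|$ for $i,j\ge1$. Gilbreath's conjecture, which goes back to Proth \cite{proth}, is that $a_{n,1}=1$ for every $n\ge1$. Odlyzko \cite{odlyzko} checked it for the primes up to $10^{13}$.

Small gaps alone do not force this behavior, as Eppstein \cite{eppstein} showed. Chase \cite{chase} proved that small random gaps do force it from some row onwards, and Chase, Hunter, and Tao \cite{cht} extended this to a Cram\'er model of the primes. For the primes themselves, the strongest result we know of is the deterministic criterion of \cite{cht}. It gives the conjecture for large $n$ under three assumptions: a Cram\'er-type bound on prime gaps, the absence of long runs of zeros in the array, and the absence of long $\{0,d\}$-valued blocks with $d>2$ in its early rows. The last two assumptions concern the nonlinear array itself, and the authors of \cite{cht} note that both look hard to establish even under the Hardy--Littlewood conjecture.

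In this paper we deduce Gilbreath's conjecture for large $n$ from hypotheses on the primes in which absolute differences do not appear. Let $\chi$ be the nontrivial character modulo $4$, and define
$$\ep_{i,j}=\prod_{k=0}^{i}\chi(p_{j+k})^{\binom{i}{k}}\qquad(i\ge1,\ j\ge2).$$
Say that there is a \emph{run of length $L$ at $(i,j)$} if $\ep_{i,j}=\dots=\ep_{i,j+L-1}=1$. If the $\chi(p_u)$ were independent fair signs, this would have probability $2^{-L}$. We ask for much less.

\begin{hypM}
There are $c,C>0$ such that, for all $j\ge2$ and $L,x\ge1$, the number of $i\le x$ with a run of length $L$ at $(i,j)$ is at most $Cj^Ce^{-L^c}x$.
\end{hypM}

The hypothesis holds almost surely for random signs, even biased and dependent ones (Proposition \ref{random}). Our other hypothesis is a standard one. For a finite set $\cH\sub\Z$, let $\fS(\cH)=\prod_p(1-|\cH\bmod p|/p)(1-1/p)^{-|\cH|}$, and call $\cH$ \emph{admissible} if $\fS(\cH)\neq0$.

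\begin{hypHL}
Fix $A\ge1$. For large $x$, uniformly over admissible $\cH\sub[0,(\log x)^A]$ with $|\cH|\le(\log\log x)^A$, the number of $m\in(x,2x]$ with $m+h$ prime for all $h\in\cH$ is
$$\left(1+O_A\big((\log x)^{-A}\big)\right)\fS(\cH)\int_x^{2x}\frac{dt}{(\log t)^{|\cH|}}.$$
\end{hypHL}

The model of Banks, Ford, and Tao \cite{bft} predicts a far smaller error in a far wider range.

\begin{theorem}\label{primes}
Assume Hypothesis M.
\begin{itemize}
\item[(a)] We have $a_{n,1}=1$ for all $n$ outside a set of density zero.
\item[(b)] If the Hardy--Littlewood conjecture also holds, then $a_{n,1}=1$ for all sufficiently large $n$.
\end{itemize}
\end{theorem}

Part (b) uses Hypothesis M only to exclude runs of $(\log m)^A$ zeros, for some $A$, among the differences of the first $m$ prime gaps. So, under the Hardy--Littlewood conjecture, the first and third assumptions of \cite{cht} can be dropped, and long runs of zeros are the only obstruction. We stress that Theorem \ref{primes} is conditional. We cannot prove Hypothesis M, and we do not know that it follows from the Hardy--Littlewood conjecture.

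Behind Theorem \ref{primes} is the following statement about arbitrary sequences. The \emph{triangle} generated by $b_1,\dots,b_n$ has this sequence as row $0$, and the absolute differences of consecutive entries of row $i$ as row $i+1$. Its \emph{final entry} is the one entry of row $n-1$. We call it \emph{$L$-free} if no row has $L$ consecutive zeros.

\begin{theorem}\label{main}
Let $H\ge2$, $L\ge1$, $R\ge16H^3L\log_2H$, and $n>3R$ be integers. Suppose $b_1,\dots,b_n\in\{0,\dots,H\}$ generate an $L$-free triangle. Then some positive integer $d$, at least as large as the final entry, divides every entry of row $R$ other than the first $R$ and the last $R$.
\end{theorem}

Note that $R$ does not depend on $n$. The criterion of \cite{cht} produces a $\{0,d\}$-valued block at one of about $\log_2H$ scales, without control over which. Theorem \ref{main} produces a block of multiples of $d$ that fills almost all of one early row. The ends of the row do have to be discarded, as the following pattern shows. It can be made as long as one likes.
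$$\begin{array}{ccccccccccccc}
0&&3&&3&&0&&3&&3&&2\\
&3&&0&&3&&3&&0&&1&\\
&&3&&3&&0&&3&&1&&\\
&&&0&&3&&3&&2&&&\\
&&&&3&&0&&1&&&&\\
&&&&&3&&1&&&&&\\
&&&&&&2&&&&&&
\end{array}$$

To apply Theorem \ref{main} to the primes, we show that large gaps are harmless as long as they are rare. Known estimates are enough for this, so the next result is unconditional.

\begin{theorem}\label{inverse}
Let $S$ be a sufficiently large integer, let $n\ge200S$, and suppose $a_{n,1}\ne1$. Then either the triangle generated by the first $n$ prime gaps has a row with at least $S^{1/100}$ consecutive zeros, or some $d\ge3$ divides $a_{i,j}$ whenever $i>100S$, $j\ge2S$, and $i+j\le n-2S+1$.
\end{theorem}

Thus, barring a long run of zeros, a single entry equal to $2$ anywhere away from the three sides of the triangle forces $a_{n,1}=1$.

\section{A General Maximum Principle}

In this section we show that, in an $L$-free triangle, a large entry can be traced upwards in a direction of our choosing. Fix non-negative integers $b_1,\dots,b_n$.

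\begin{definition}
A \emph{cell} is an interval of integers $K=[j,m]\sub[1,n]$. Its \emph{depth} is $m-j$. Its \emph{value} $f(K)=f[j,m]$ is defined by $f[j,j]=b_j$ and
$$f[j,m]=\big|f[j,m-1]-f[j+1,m]\big|.$$
So row $i$ lists the values of the cells of depth $i$. A \emph{chain} is a sequence of cells, each obtained from the previous one by deleting an endpoint. If $K$ has depth at least $s$, then $T_s(K)$ is the set of cells obtained from $K$ by at most $s$ such deletions; it is a triangle with $s+1$ rows. A cell $J$ is \emph{$d$-divisible at depth $i$} if all its subcells of depth $i$ have values in $d\Z$. In that case the same holds at all greater depths.
\end{definition}

The next lemma, and the first half of the one after it, are variants of \cite[Lemmas 3.2 and 3.3]{chase}.

\begin{lemma}\label{chain}
Let $d\ge0$ and let $J$ be $d$-divisible at depth $i$. If a chain of subcells of $J$ with values in $d\Z$ runs from depth $i-1$ to depth $i'\le i-1$, then $J$ is $d$-divisible at depth $i'$. In particular, an $L$-free triangle has no chain of $L$ zeros.
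\end{lemma}

\begin{proof}
The subcells of $J$ of depth $i-1$ have values congruent to one another modulo $d$. One of them is on the chain, so all have values in $d\Z$. Now repeat. For the last assertion, take $d=0$ and let $J$ be the largest cell of the chain.
\end{proof}

For the rest of this section, the triangle is $L$-free.

\begin{lemma}\label{slide}
Let $K=[j,m]$ have value $k$ and depth at least $s\ge L$, and suppose $f\le k$ on $T_s(K)$. Then $f$ takes only the values $0$ and $k$ on $T_s(K)$. Moreover $k\ge1$, and there are $t,t'\in[1,L]$ with $f[j,m-t]=f[j+t',m]=k$.
\end{lemma}

\begin{proof}
Since $|x-y|\le\max(x,y)$ for $x,y\ge0$, there is a chain from $K$ to the top row of $T_s(K)$ along which values do not decrease. They all equal $k$, so Lemma \ref{chain} shows that all values on $T_s(K)$ lie in $k\Z$, and hence in $\{0,k\}$. The cells $[j,m-t]$ with $1\le t\le L$ form a chain, so one has nonzero value. The same goes for the cells $[j+t',m]$.
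\end{proof}

We draw two consequences. The first will replace Cram\'er's conjecture.

\begin{lemma}\label{cover}
Let $K$ be a cell with $f(K)\ge2$. For every $w\in K$, there is some $u\in K$ with $b_u\ge f(K)$ and $|u-w|<Lb_u$.
\end{lemma}

\begin{proof}
Start with $J=K$, and repeat the following while $J$ has depth at least $2L$. If $T_L(J)$ contains a cell of larger value, replace $J$ by that cell, and call this a \emph{jump}. Otherwise, use Lemma \ref{slide} to shorten $J$ by between $1$ and $L$, at an endpoint farthest from $w$, without changing its value.

A jump increases the distance from $w$ to the interval $J$ by at most $L$. The other move leaves this distance unchanged, because the endpoint being moved is at least $L$ away from $w$. So if there are $t$ jumps in all, we stop at a cell $J$ of depth less than $2L$, within $tL$ of $w$, with $f(J)\ge f(K)+t$. Some $u\in J$ has $b_u\ge f(J)\ge t+2$, and $|u-w|<(t+2)L\le Lb_u$.
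\end{proof}

The second is a strong maximum principle: a maximum attained away from the boundary of a region forces rigid structure.

\begin{lemma}\label{maxprinciple}
Let $J=[j,m]$ and $K\supseteq[j-2L,m+2L]$ be cells, and let $k=f(K)$. If $f(I)\le k$ whenever $J\sub I\sub K$, then $K$ is $k$-divisible at depth $m-j+4L$.
\end{lemma}

\begin{proof}
Consider the cells $I$ of value $k$ with $[j-L,m+L]\sub I\sub K$ that can be reached from $K$ by a chain with values in $\{0,k\}$. The cell $K$ is one of them; let $I$ be a minimal one. Every cell of $T_L(I)$ contains $J$, so Lemma \ref{slide} applies to $I$. If $I$ extended beyond $[j-2L,m+2L]$ on either side, we could shorten it on that side, contradicting minimality. So $I$ has depth at most $m-j+4L$, and Lemma \ref{chain} finishes the proof.
\end{proof}

\section{An Upper Bound by a Greatest Common Divisor}

As in \cite{cht}, a pigeonhole argument provides a large $\{0,k\}$-valued triangle. We extend its top row to the right and keep track of the greatest common divisor of the entries seen so far. The point of the next proposition is that each time this divisor drops, the values below soon drop with it.

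\begin{proposition}\label{gcd}
Let $H\ge2$, $L\ge1$, $R\ge16H^3L\log_2H$, and $n\ge3R$ be integers, and suppose $b_1,\dots,b_n\in\{0,\dots,H\}$ generate an $L$-free triangle. Then there are $j_0\ge1$ and $i\ge0$, with $j_0+i\le R$, for which the following holds. Let $g(m)$ be the greatest common divisor of the values of the subcells of $[j_0,m]$ of depth $i$. Then, for $R\le m\le n$, we have $1\le g(m)\le H$, and
$$f(K)\le g(m)\quad\text{for every cell }K\supseteq[j_0,m+2HL].$$
\end{proposition}

\begin{proof}
Put
$$\lambda=\lfloor\log_2H\rfloor+1,\qquad\tau=2HL,\qquad\rho=(\lambda+2)\tau,\qquad s=H\rho.$$
Then $(H+1)s\le12H^3L\log_2H<R$. Start with $P=[1,R]$. As long as $T_s(P)$ contains a cell of value larger than $f(P)$, replace $P$ by such a cell. This happens at most $H$ times, so $P$ always has depth at least $s$. Say we stop at $P=[j_0,m_0]$, with value $k$. By Lemma \ref{slide}, $k\ge1$ and $T_s(P)$ is $\{0,k\}$-valued. Let $i=m_0-j_0-s$ be the depth of its top row, and define $g(m)$ as in the statement for all $m\in[m_0,n]$. Then $g(m_0)=k$ and $g(m+1)\mid g(m)$, so $1\le g(m)\le H$.

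For $g(n)\le\kappa\le H$, let $t_\kappa$ be the least $m\ge m_0$ with $g(m)\le\kappa$, and let
$$J_\kappa=[\,j_0+\kappa\rho,\ t_\kappa+2L(H-\kappa)\,].$$
This interval is nonempty, as $j_0+\kappa\rho\le j_0+s\le m_0$. We claim that
\begin{equation}\label{claim}
\text{every cell containing $J_\kappa$ has value at most $\kappa$.}
\end{equation}
This suffices, since for $\kappa=g(m)$ we have $t_\kappa\le m$ and thus $J_\kappa\sub[j_0,m+\tau]$.

We prove \eqref{claim} by downward induction, the case $\kappa=H$ being trivial. Let $\kappa>g(n)$, assume \eqref{claim} for $\kappa,\kappa+1,\dots,H$, and suppose some cell $K\supseteq J_{\kappa-1}$ has $f(K)\ge\kappa$. We will show that $\kappa$ divides $g(t_{\kappa-1})$, which is impossible since $1\le g(t_{\kappa-1})\le\kappa-1$.

Let $j_1=j_0+(\kappa-1)\rho$ be the left endpoint of $J_{\kappa-1}$. The interval $J_{\kappa-1}$ extends at least $2L$ beyond $J_\kappa$ on both sides. So $f(K)=\kappa$, and Lemma \ref{maxprinciple} applies with $J=J_\kappa$. It shows that $K$ is $\kappa$-divisible at depth
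$$t_\kappa+2L(H-\kappa+2)-j_1-\rho\ \le\ t_\kappa+\tau-j_1-\rho\ \le\ (t_\kappa-\lambda\tau)-(j_1+L).$$
Since $j_1+L\le j_0+s\le m_0$, we deduce that
\begin{equation}\label{box}
\kappa\mid f[j,m]\quad\text{for }j_1\le j<j_1+L\text{ and }\max(m_0,t_\kappa-\lambda\tau)\le m\le t_{\kappa-1}.
\end{equation}

Next we find some $m_1$ with $\max(m_0,t_\kappa-\lambda\tau)\le m_1\le t_\kappa$ and
\begin{equation}\label{settled}
f[j,m_1]\le g(m_1)\quad\text{for }j_1\le j<j_1+L.
\end{equation}
If $m_0\ge t_\kappa-\lambda\tau$, take $m_1=m_0$; the cells in question then lie in $T_s(P)$. Otherwise, consider the numbers $g(t_\kappa-r\tau)$ for $0\le r\le\lambda$. Each divides the next, all lie in $[1,H]$, and $2^\lambda>H$. So two consecutive ones are equal, say $g(m_1)=g(m_1-\tau)=\kappa'$. As $m_0\le m_1-\tau<t_\kappa$, we have $\kappa'>\kappa$. Also $t_{\kappa'}\le m_1-\tau$, so each cell in \eqref{settled} contains $J_{\kappa'}$. The induction hypothesis for $\kappa'$ now gives \eqref{settled}.

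The $L$ cells in \eqref{settled} lie in $[j_0,m_1]$ and have depth at least $m_0-j_0-s=i$, so their values are multiples of $g(m_1)$. They form a chain, so one of the values is nonzero, and it must equal $g(m_1)$. By \eqref{box}, $\kappa\mid g(m_1)$. That is, $[j_0,m_1]$ is $\kappa$-divisible at depth $i$.

Together with \eqref{box}, this shows that $\kappa\mid f[j_1,m]$ for all $m$ with $j_1+i\le m\le t_{\kappa-1}$. By Lemma \ref{chain}, $[j_1,t_{\kappa-1}]$ is also $\kappa$-divisible at depth $i$. Since $j_1+i\le m_1$, every subcell of $[j_0,t_{\kappa-1}]$ of depth $i$ lies in $[j_0,m_1]$ or in $[j_1,t_{\kappa-1}]$. Hence $\kappa\mid g(t_{\kappa-1})$, as we wanted.
\end{proof}

\section{Finishing the Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{gcd} and let $d=g(n-R)$. Since $2HL\le R$, we have $f[1,n]\le d$. Since $j_0\le R$ and $i<R$, the cell $[R+1,n-R]$ is $d$-divisible at depth $R$.
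\end{proof}

An example in \cite{chase} shows that a common factor can appear in a row without being present in any earlier row. Proposition \ref{gcd} also implies that, in an $L$-free triangle, this can only happen near the top.

\begin{corollary}\label{notop}
Under the hypotheses of Proposition \ref{gcd}, any positive integer $d$ dividing every entry of row $R$ also divides every entry of row $R-1$.
\end{corollary}

\begin{proof}
Keep the notation of the proof of Proposition \ref{gcd}, and note that $2\lambda\tau\le R$. As before, two consecutive numbers among $g(2R+2r\tau)$, $0\le r\le\lambda$, are equal, say $g(m)=g(m+2\tau)$. The $L$ cells $[j_0,m']$ with $m+\tau\le m'<m+\tau+L$ have values that are at most $g(m)$ and divisible by $g(m)$. They form a chain, so one has value exactly $g(m)$. Its depth is at least $R$, so $d\mid g(m)$. Therefore $d$ divides the entry $f[j_0,j_0+R-1]$ of row $R-1$, and Lemma \ref{chain} gives the rest of that row.
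\end{proof}

We will use the corollary inside larger triangles, in the following form.

\begin{corollary}\label{lift}
In any triangle, let $J$ be $d$-divisible at depth $D$, with $d\ge1$. Let $H,L,R$ be as in Proposition \ref{gcd}. Suppose some $3R$ consecutive subcells of $J$ of depth $D-R$ have values at most $H$ and generate an $L$-free triangle. Then $J$ is $d$-divisible at depth $D-1$.
\end{corollary}

\begin{proof}
By Corollary \ref{notop}, $d$ divides the value of some subcell of $J$ of depth $D-1$. Apply Lemma \ref{chain}.
\end{proof}

\section{Proof of Theorem \ref{inverse}}

From now on $b_u=p_{u+1}-p_u$, so that $f[j,m]=a_{m-j+1,j}$. As $b_1=1$ and all other gaps are even, $f[j,m]$ is odd exactly when $j=1$. In particular, if $a_{n,1}=f[1,n]$ is not $1$, it is at least $3$. We call a cell $L$-free if its subcells form an $L$-free triangle.

Heath-Brown \cite{hb} proved that $\sum_{p_u\le x}b_u^2\ll_\delta x^{23/18+\delta}$ for every $\delta>0$. Since $23/18<1.28$, it follows that
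\begin{equation}\label{meansquare}
\sum_{u\le U}b_u^2\ll U^{1.28}\qquad\text{and}\qquad b_u\ll u^{0.64}.
\end{equation}
Below, $S$ and $U$ are integers, and $L_U=\lceil U^{1/100}\rceil$.

\begin{lemma}\label{size}
For $U$ large, every $L_U$-free cell $K\supseteq[U,2U]$ has $f(K)\le U^{0.295}$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma \ref{cover}, for each $w\in[U,2U]$ there is some $u$ with $b_u>U^{0.295}$ and $|u-w|<L_Ub_u$. We must have $u\le4U$, since otherwise $|u-w|\ge u/2$ while $L_Ub_u\ll u^{0.65}$. Counting the points $w$ gives
$$U\le\sum_{\substack{u\le4U\\ b_u>U^{0.295}}}2L_Ub_u\ll U^{0.01+1.28-0.295}=U^{0.995},$$
which is false for large $U$.
\end{proof}

\begin{definition}
A triangle is \emph{$U$-tame} if it is $L_U$-free and its entries are at most $U^{0.3}$. Given $n\ge U$, we write $\nabla_U=T_{U-1}([1,n])$ for the last $U$ rows of the triangle generated by $b_1,\dots,b_n$.
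\end{definition}

For $U$ large, the parameters $H=\lfloor U^{0.3}\rfloor$ and $L=L_U$ satisfy $16H^3L\log_2H\le U/20$. So for a $U$-tame triangle, we may take any $R\ge U/20$ in Theorem \ref{main} and Corollary \ref{lift}. Also, if $U\le n/3$, every cell of $\nabla_U$ contains $[U,2U]$. Thus Lemma \ref{size} shows that, for $U$ large,
\begin{equation}\label{tame}
\text{if $U\le n/3$ and $[1,n]$ is $L_U$-free, then $\nabla_U$ is $U$-tame.}
\end{equation}

We prove a little more than Theorem \ref{inverse}, by allowing longer runs of zeros away from the two ends of the left side of the triangle. This will be needed for Theorem \ref{primes}(a).

\begin{proposition}\label{block}
Let $S$ be large and $n\ge200S$. Suppose that
\begin{itemize}
\item[(i)] $[1,\min(n,100U)]$ is $L_U$-free for every $U\ge S$, and
\item[(ii)] $\nabla_U$ is $U$-tame whenever $7S\le U\le n/3$.
\end{itemize}
Then, for each cell $K$ of $\nabla_S$, there is a positive integer $d$ with $f(K)\le d\le S^{0.3}$ such that $[2S,n-2S]$ is $d$-divisible at depth $100S$.
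\end{proposition}

\begin{proof}
Write $K=[j,m]$. The triangle $T_{6S-1}(K)$ lies in $\nabla_{7S}$, so by (ii) we may apply Theorem \ref{main} to it with $R=S$. We obtain a positive integer $d\ge f(K)$ such that $J=[j+S,m-S]$ is $d$-divisible at depth $m-j-5S+1\le n-5S$. Note that $J\supseteq[2S,n-2S]$ and $|J|\ge n-3S$.

We now lower the depth one step at a time. Suppose $J$ is $d$-divisible at depth $D$, where $100S<D\le n-5S$. By Corollary \ref{lift}, we may pass to depth $D-1$ if, for some large $U$ and some $R\ge U/20$, there are $3R$ consecutive subcells of $J$ of depth $D-R$ that generate a $U$-tame triangle.

If $D\ge5n/6$, take $U=2(n-D)\in[10S,n/3]$ and $R=\lfloor U/10\rfloor$. The number of subcells of $J$ of depth $D$ is at least $n-D-3S\ge\frac25(n-D)\ge2R$, so there are at least $3R$ of depth $D-R$. They lie in $\nabla_U$, which is $U$-tame by (ii).

If $D<5n/6$, take $U=\lfloor D/10\rfloor\ge10S$ and $R=\lfloor U/4\rfloor$, and use the cells $[v,v+D-R]$ with $U-3R<v\le U$. Each contains $[U,2U]$. All lie in $[2S,U+D]$, and $U+D\le\min(n-2S,100U)$. By (i) and Lemma \ref{size}, they generate a $U$-tame triangle.

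Hence $J$ is $d$-divisible at depth $100S$. To bound $d$, consider the chain of cells $[2S,m']$ with $102S\le m'\le103S$. Their values are multiples of $d$. By (i) with $U=2S$, one of the values is nonzero, and by Lemma \ref{size} it is at most $(2S)^{0.295}\le S^{0.3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inverse}]
If the first alternative fails, then $[1,n]$ is $L_U$-free for every $U\ge S$. So (i) holds, and (ii) follows from \eqref{tame}. Proposition \ref{block} with $K=[1,n]$ gives some $d\ge3$ such that $[2S,n-2S]$ is $d$-divisible at depth $100S$. This is the second alternative.
\end{proof}

\section{Proof of Theorem \ref{primes}}

For $i\ge1$ and $j\ge2$ we have $\ep_{i,j}=(-1)^{a_{i,j}/2}$. Indeed, this is clear for $i=1$, and both sides satisfy the recursion $\ep_{i+1,j}=\ep_{i,j}\ep_{i,j+1}$. So $L$ consecutive zeros starting at $a_{i,j}$ give a run of length $L$ at $(i,j)$; here $j\ge2$ because $a_{i,1}$ is odd. If the zeros are values of subcells of $[1,m]$, then $i,j\le m$, and Hypothesis M gives $1\le Cm^{C+1}e^{-L^c}$. Hence there is some $A\ge1$ such that
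\begin{equation}\label{nozeros}
\text{$[1,m]$ is $\lceil(\log m)^A\rceil$-free for all large $m$.}
\end{equation}

It remains to rule out the common divisor $d$. One string of congruent primes is enough for this.

\begin{lemma}\label{string}
Suppose $[j,m]$ is $d$-divisible at depth $D$, and some $D+2$ consecutive primes among $p_j,\dots,p_{m+1}$ are congruent to one another modulo $d$. Then all of $p_j,\dots,p_{m+1}$ are congruent modulo $d$.
\end{lemma}

\begin{proof}
The $D+1$ gaps in the string are multiples of $d$, so they generate a triangle of multiples of $d$. It contains a chain from depth $D$ to depth $0$. By Lemma \ref{chain}, $[j,m]$ is $d$-divisible at depth $0$.
\end{proof}

Shiu \cite{shiu} proved that, for every $d\ge3$, each reduced residue class modulo $d$ contains arbitrarily long strings of consecutive primes. To use this we need $d$ and $D$ to be bounded, and we can arrange that for most $n$.

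\begin{proof}[Proof of Theorem \ref{primes}(a)]
Fix a large $S_0$. By \eqref{nozeros}, condition (i) of Proposition \ref{block} holds for all $S\ge S_0$ and all $n$. Call $n$ \emph{good} if $\nabla_U$ is $L_U$-free whenever $S_0\le U\le n$. If $n$ is not good, then for some $U\ge S_0$ there is a run of length $L_U$ at some $(i,j)$ with $2\le j\le U$ and $n-U<i\le n$. By Hypothesis M, the number of such $n\le x$ is at most
$$Cx\sum_{U\ge S_0}U^{C+2}\exp(-U^{c/100}).$$
The sum tends to $0$ as $S_0\to\infty$. So it suffices to show that $a_{n,1}=1$ whenever $n$ is good and large in terms of $S_0$.

For such $n$, we claim that $\nabla_S$ is $S$-tame whenever $S_0\le S\le n/3$. For $S\ge\sqrt n$, this follows from \eqref{nozeros} and \eqref{tame}. For smaller $S$ we use downward induction. The induction hypothesis gives condition (ii) of Proposition \ref{block}, so every cell of $\nabla_S$ has value at most $S^{0.3}$. And $\nabla_S$ is $L_S$-free because $n$ is good. This proves the claim.

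Now suppose $a_{n,1}\ne1$. Proposition \ref{block}, with $S=S_0$ and $K=[1,n]$, gives some $d$ with $3\le d\le S_0$ such that $[2S_0,n-2S_0]$ is $d$-divisible at depth $100S_0$. By Shiu's theorem, once $n$ is large in terms of $S_0$, the primes $p_{2S_0},\dots,p_{n-2S_0}$ include $100S_0+2$ consecutive ones that are $1\bmod d$, as well as one that is $-1\bmod d$. This contradicts Lemma \ref{string}.
\end{proof}

For part (b) we need two consequences of the Hardy--Littlewood conjecture. Both come from routine arguments in the spirit of Gallagher \cite{gallagher}.

\begin{lemma}\label{hl}
Assume the Hardy--Littlewood conjecture, fix $B\ge1$, and let $x$ be large.
\begin{itemize}
\item[(a)] The sum of the $b_u$ with $u\le x$ and $b_u>(\log x)^{B+5}$ is at most $x/(\log x)^B$.
\item[(b)] For all positive integers $d,k\le(\log\log x)^B$, there are $k$ consecutive primes in $(x,3x)$ that are congruent to one another modulo $d$.
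\end{itemize}
\end{lemma}

We first finish the proof of Theorem \ref{primes}. Theorem \ref{inverse} gives divisibility at a depth that is a large power of $\log n$, and strings of congruent primes below $p_n$ are not expected to be that long. However, the divisible block reaches back to primes of size $(\log n)^{O(1)}$. There the runs of zeros and most gaps are far shorter, which lets us lower the depth to a power of $\log\log n$.

\begin{proof}[Proof of Theorem \ref{primes}(b)]
Suppose $n$ is large and $a_{n,1}\ne1$. Let $S=\lceil(\log n)^{100A}\rceil$. By \eqref{nozeros} and Theorem \ref{inverse}, there is some $d\ge3$ such that $J=[2S,n-2S]$ is $d$-divisible at depth $100S$. Put
$$L=\lceil(\log 200S)^A\rceil,\qquad H=\lceil(\log 200S)^{A+6}\rceil,\qquad R=\lceil16H^3L\log_2H\rceil.$$
All three are at most $(\log\log n)^{O_A(1)}$, and $[1,200S]$ is $L$-free by \eqref{nozeros}. Lemma \ref{hl}(a), with $B=A+1$, gives
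$$\sum_{\substack{u\le200S\\ b_u>H}}2Lb_u\ll\frac{S}{\log S}.$$
So some $w\in[3S,4S]$ has $|u-w|\ge Lb_u$ for every $u\le200S$ with $b_u>H$. By Lemma \ref{cover}, every subcell of $[1,200S]$ containing $w$ has value at most $H$.

For $4R<D\le100S$, the $3R$ cells $[v,v+D-R]$ with $w-3R<v\le w$ all contain $w$ and lie in $[2S,104S]\sub J$. Repeated use of Corollary \ref{lift} therefore shows that $J$ is $d$-divisible at depth $4R$. Also $d\le H$, since one of the cells $[w,w+4R+t]$ with $0\le t<L$ has nonzero value.

By Lemma \ref{hl}(b), some $4R+2$ consecutive primes in $(n/3,n)$ are congruent modulo $d$. As $p_{2S}<n/3$ and $p_{n-2S}>n$, Lemma \ref{string} shows that all primes in $(n/3,n)$ are congruent modulo $d$. But $3\le d\le\log n$, so by the Siegel--Walfisz theorem both of the classes $\pm1\bmod d$ contain such primes. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hl}]
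For (a), let $h=\lfloor\frac12(\log x)^{B+5}\rfloor$ and let $\nu(m)$ be the number of primes in $(m,m+h]$. With $C_2=\prod_{p>2}(1-(p-1)^{-2})$, we have for $r\ge1$ that
$$\fS(\{0,r\})=2C_2\sum_{\substack{q\text{ odd, squarefree}\\ 2q\mid r}}\ \prod_{p\mid q}\frac1{p-2}.$$
Hence $\sum_{r\le z}\fS(\{0,r\})\le C_2z\prod_{p>2}(1+\frac1{p(p-2)})=z$. So the sum of $\fS(\{h_1,h_2\})$ over ordered pairs of distinct $h_1,h_2\in[1,h]$ is at most $h^2$.

Let $\sqrt x\le y\le x^2$ and $I=\int_y^{2y}(\log t)^{-2}dt$. With all sums over $y<m\le2y$,
$$\sum\nu(m)^2\le h^2I+O(hy),\qquad\sum\frac{\nu(m)}{\log m}=hI+O(y),\qquad\sum\frac1{(\log m)^2}=I+O(1).$$
The first estimate is the Hardy--Littlewood conjecture for pairs, with exponent $B+6$. The second is the prime number theorem with its classical error term. It follows that $\sum(\nu(m)-h/\log m)^2\ll hy$, so $\nu(m)=0$ for only $O(y(\log y)^2/h)$ of these $m$. Summing over dyadic ranges, $\nu(m)=0$ for only $O(x/(\log x)^{B+2})$ positive integers $m\le2x\log x$. A gap $b_u>2h$ with $u\le x$ accounts for $b_u-h\ge b_u/2$ of them, which proves (a).

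For (b), we may take $k=\lfloor(\log\log x)^B\rfloor$. Let $r_1<\dots<r_k$ be the first $k$ primes greater than $k$, and let $\cH=\{dr_1,\dots,dr_k\}$. This set is admissible: modulo a prime $p\le k$, it occupies only the class $0$ if $p\mid d$, and it misses that class otherwise. Its largest element $W$ is at most $(\log\log x)^{3B}$.

Let $h'\in[0,W]\setminus\cH$. Passing from $\cH$ to $\cH\cup\{h'\}$ multiplies the factor of $\fS$ at a prime $p\le W$ by at most $(1-1/p)^{-1}$, and the factor at a prime $p>W$ by
$$\frac{1-(k+1)/p}{(1-k/p)(1-1/p)}\le1.$$
So $\fS(\cH\cup\{h'\})\le W\fS(\cH)$. Now consider the $m\in(x,2x]$ for which $m+\cH$ consists of primes. By the conjecture such $m$ exist, and $m+h'$ is also prime for only a proportion $O(W/\log x)$ of them (for none, if $\cH\cup\{h'\}$ is inadmissible). As $W^2=o(\log x)$, there is some such $m$ for which no $m+h'$ is prime. Then $m+\cH$ is the required string.
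\end{proof}

\section{Additional Mathematical Remarks}

We first justify Hypothesis M heuristically. Consecutive primes are expected to be correlated modulo $4$ (see \cite{los}), so it matters that the hypothesis tolerates dependence and bias.

\begin{proposition}\label{random}
Let $\theta<1$. Replace $\chi(p_2),\chi(p_3),\dots$ by random signs, each of which takes either value with probability at most $\theta$ conditionally on the earlier ones. Then Hypothesis M holds almost surely, with $c=1/2$ and some $C$.
\end{proposition}

\begin{proof}
Fix $j$. A run of length $L$ at $(i,j)$ forces $\ep_{i,j}=\ep_{i+1,j}=\dots=\ep_{i+L-1,j}=1$. Now $\ep_{i,j}$ is the sign with index $i+j$ times a function of the earlier signs. So the indicators of the events $\ep_{i,j}=1$, $i\ge1$, can be coupled to lie below independent Bernoulli variables of mean $\theta$. By the maximal ergodic inequality for those variables, the probability that, for some $x$, more than $Cj^2\theta^{L/2}x$ indices $i\le x$ have a run of length $L$ at $(i,j)$ is at most $\theta^{L/2}/(Cj^2)$. Sum over $j$ and $L$, let $C\to\infty$, and note that $\theta^{L/2}\ll_\theta e^{-\sqrt L}$.
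\end{proof}

The Hardy--Littlewood conjecture enters only through Lemma \ref{hl}. Part (a) of that lemma also follows from Cram\'er's conjecture, or from the Riemann hypothesis by Selberg's bound $\sum_{p_u\le x}b_u^2/p_u\ll(\log x)^3$ \cite{selberg}. As for part (b), Maynard \cite[Theorem 3.3]{maynard} has found strings of $\gg\log\log x$ congruent primes below $x$ unconditionally, whereas we need a fixed power of that length.

Lemma \ref{cover} also strengthens the numerical evidence. Odlyzko \cite{odlyzko} found that $a_{635,u}\le2$ for all $u\le3\times10^{11}$. Suppose that $p_{u+1}-p_u\le2(\log p_u)^2$ for all $u\ge2$, so that $a_{635,u}\le3(\log u)^2$ beyond this range. Applying Lemma \ref{cover} to the sequence $(a_{635,u})_u$ with $w=1$, we see that any counterexample to Gilbreath's conjecture must be preceded by a row with $10^8$ consecutive zeros.

Finally, $R$ must be at least of order $HL$ in Theorem \ref{main}. Let $Q$ be a power of $2$, let $H\ge8$, and let $n=(H-2)Q$. For $u<n$, let $b_u=1$ if $Q\mid u$ and $3Q\nmid u$, and $b_u=0$ otherwise; let $b_n=H$. Apart from their last entries, the rows are initial segments of nonzero $\{0,1\}$-valued sequences of period $3Q$, and every $Q^{\text{th}}$ row is supported on multiples of $Q$. So the triangle is $(3Q+1)$-free, and $f[j,n-1]=0$ unless $Q\mid j$. The final entry is therefore at least $H-n/Q=2$, and the conclusion of Theorem \ref{main} fails for $1\le R\le(H-5)Q/3$. Thus the dependence on $L$ is sharp. We do not know the correct power of $H$.

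\end{document}
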